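\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\bG}{\mathbf G}
\newcommand{\rG}{\mathrm G}
\newcommand{\rH}{\mathrm H}
\newcommand{\rM}{\mathrm M}
\newcommand{\rT}{\mathrm T}
\newcommand{\rV}{\mathrm V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
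\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sC}{\mathsf C}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sH}{\mathsf H}
\newcommand{\sM}{\mathsf M}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
\newcommand{\TF}{\widetilde F}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Cubic-triple product Selmer groups of arbitrary elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Multiplicative induction attaches a motive of rank $8$ over $\Q$ to an elliptic curve $E$ over a totally real cubic field $F$. Under three hypotheses on $E$, Y.~Liu proved that a nonzero central $L$-value forces the $p$-adic Bloch--Kato Selmer group of this motive to vanish for almost all $p$. We remove all three hypotheses. We also treat small primes, primes of bad reduction, congruence primes and residually reducible primes. For instance, if $F$ is not Galois and $E$ is not a $\Q$-curve, then at most one prime, which depends only on $F$, is left out.
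\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}\label{ss:main}

Let $F\subset\overline\Q$ be a totally real cubic field with normal closure $\TF$, and let $E$ be an elliptic curve over $F$. By \cite{DNS20}, $E$ is modular; let $\Pi$ be the corresponding automorphic representation. We study the \emph{cubic-triple product motive}
\[\sM(E)\coloneqq(\otimes\Ind_F^\Q\mathsf h^1(E))(2),\]
which is polarized of rank $8$. Its $L$-function is the twisted triple product $L$-function of $\Pi$, shifted so that the center is $s=0$. The Bloch--Kato conjecture predicts that
\begin{equation}\label{eq:bk}
L(0,\sM(E))\neq0\quad\Longrightarrow\quad\rH^1_f(\Q,\sM(E)_p)=0
\end{equation}
for every $E$ and every prime $p$.

Recall that $E$ is a \emph{$\Q$-curve} if it is isogenous over $\overline\Q$ to its conjugates. This includes all curves with geometric complex multiplication (CM). Y.~Liu \cite[Theorem 1.2]{Liu19} proved \eqref{eq:bk} for almost all $p$ under three hypotheses. The first asks that $E$ be semistable above the primes where the local root number is $-1$. The other two say together that $E$ is not a $\Q$-curve. The primes he excludes comprise all $p<11$, the primes $13$ and $19$, the divisors of the conductor, of the discriminant of $F$ and of a ray class number, the congruence primes of $\Pi$, and the primes at which the joint residual image of the three conjugates of $E$ is not maximal.

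A $\Q$-curve $E$ without CM is isogenous over $F$ to the twist, by a quadratic character $\chi$, of a curve defined over $\Q$ \cite[Theorem 2.7]{CN21}. Let $E_0/\Q$ be the twist of the latter curve by the transfer of $\chi$ to $\Q$. The transfer of the restriction of a character is its cube, so
\begin{equation}\label{eq:E0}
\sM(E)_p\simeq\sM(E_0\otimes F)_p\qquad\text{for every }p.
\end{equation}

\begin{theorem}\label{th:main}
Let $E$ be any elliptic curve over $F$ with $L(0,\sM(E))\neq0$. Then $\rH^1_f(\Q,\sM(E)_p)=0$ in each of the following cases.
\begin{enumerate}
\item $p\geq5$, and the image of $\rG_F$ in $\GL(E[p])$ contains $\SL_2(\FF_p)$.
\item $E$ has CM, and $p$ is arbitrary.
\item $E$ is not a $\Q$-curve, $F/\Q$ is not Galois, and $\TF\cap\Q(\mu_{p^\infty})=\Q$.
\item $E$ is not a $\Q$-curve, $F/\Q$ is Galois, $p\geq5$, $F\not\subset\Q(\mu_p)$, and either $p\equiv2\bmod3$ or $E[p]$ is irreducible.
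\item $E$ is a $\Q$-curve without CM, and $\TF\cap\Q(E_0[p^\infty])=\Q$.
\end{enumerate}
\end{theorem}

Cases (1) and (2), with Serre's open image theorem \cite{Ser72}, give the first part of the next statement. Case (3) gives the second.

\begin{corollary}
\leavevmode
\begin{enumerate}
\item For every elliptic curve $E$ over $F$, \eqref{eq:bk} holds for all but finitely many $p$.
\item If the discriminant of $F$ is neither a square nor a prime times a square, and $E$ is not a $\Q$-curve, then \eqref{eq:bk} holds for \emph{every} prime $p$.
\end{enumerate}
\end{corollary}

\begin{remark}
The theorem covers curves that come from $\Q$, a case raised in \cite[Remark 1.5]{Liu19}. There $\sM(E)$ is the sum of a symmetric cube and of the twist of $E_0$ by an even Artin representation; see \eqref{eq:split}. Under further hypotheses, the first summand is studied in \cite{Wan22,Swe25}, and the Mordell--Weil group of the second in \cite{DR17}. Liu and Tian \cite{LT20} proved a rank one counterpart of Liu's theorem, under hypotheses of the same kind. The results of \cite{LTXZZ,Pen25} concern motives with regular Hodge--Tate weights, which $\sM(E)$ does not have.
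\end{remark}

\begin{remark}
As in \cite{BD05,Liu16,Liu19}, we annihilate the Selmer group by ramified classes obtained from level raising. We allow errors that are bounded independently of the depth of the congruence, as Nekov\'a\v r \cite{Nek12} did for Shimura curves. We rely on Liu's semistable model at an inert prime and on his intersection numbers, but not on his level raising theorem. The main new point is that the singular quotient of the local Galois cohomology need not be computed. We write down one vertical cycle, and cohomology with supports turns it into a Hecke eigenclass on the generic fiber. This needs no multiplicity one statement modulo $p$ and no Tate conjecture. It also avoids the adjoint Selmer groups used for a similar purpose in \cite{Swe25}. We do this both at inert primes and at primes with two factors in $F$; primes of the second kind are used in \cite{Liu16} for the product of a curve and a surface.
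\end{remark}

\begin{remark}\label{re:limit}
We do not prove \eqref{eq:bk} for all pairs $(E,p)$. For $E$ without CM, our method needs exactly one thing of $p$: the existence of suitable elements of $\rG_\Q$ (Definition \ref{de:admissible} and Theorem \ref{th:annihilate}). This is a real restriction. Suppose that $F$ is Galois and that $E$ has a $7$-isogeny with character $\psi$, such that the transfer of $\psi^2$ cuts out $F$. For $\tau\notin\rG_F$, the eigenvalues of $\tau^3$ on $E[7]$ are $\psi(\tau^3)$ and $\pm\psi(\tau^3)^{-1}$. Neither is $1$, so there is no suitable element for $p=7$.
\end{remark}

\subsection{Outline of the article}

In \S\ref{ss:2} we explain how a vertical cycle on a semistable threefold produces a Hecke eigenclass on the generic fiber. In \S\ref{ss:3} we apply this to Hilbert threefolds and prove a reciprocity law (Theorem \ref{th:reciprocity}). We then control, uniformly in the level raising prime, the torsion in their cohomology and the Galois action on it. In \S\ref{ss:4} we construct ramified classes and prove Theorem \ref{th:main}. The group theory that provides the required Galois elements is in Appendix \ref{ss:a}.

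\subsection{Notation and conventions}

\begin{itemize}
\item The prime $p$ is arbitrary, $\varepsilon$ is the $p$-adic cyclotomic character, and $\Lambda=\Z/p^n$ with $n$ varying.
\item $\rG_K$ is the absolute Galois group of a field $K$. We write $\mathrm I_\ell$ for an inertia group at $\ell$ and $\Frob_\ell$ for an arithmetic Frobenius.
\item We call an element of $\rG_\Q$ a \emph{$3$-cycle} or a \emph{transposition} according to its action on the three embeddings $\sigma_1=\mathrm{id},\sigma_2,\sigma_3$ of $F$.
\item For a prime $\ell\neq p$, we put $O=\Z_\ell^{\mathrm{ur}}$, with fraction field $L$ and residue field $k$.
\item Cohomology of schemes is \'etale. The numbering of \cite{Liu19} is that of the arXiv version.
\end{itemize}

\section{Vertical cycles and Hecke eigenclasses}\label{ss:2}

For a smooth proper $L$-scheme $X$ of pure dimension $r$, we have the trace map
\[\int_X\colon\rH^{2r+1}(X,\Lambda(r+1))\to\rH^1(L,\Lambda(1))=\Lambda.\]
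Consider the following data.
\begin{itemize}
\item A proper strictly semistable $O$-scheme $\cY$ of relative dimension $3$, with generic fiber $X$. It is defined over the unramified extension of $\Z_\ell$ of degree $m$, and $\Phi=\Frob_\ell^m$.
\item A commutative $\Z_p$-algebra $\TT$ acting by finite \'etale correspondences of $\cY$ that commute with $\Phi$, and a character $\lambda\colon\TT\to\Z_p$.
\item A closed subset $W\subset\cY_k$, stable under $\Phi$ and under the correspondences.
\item A morphism $\theta\colon\cC\to\cY$ from a proper strictly semistable $O$-curve.
\end{itemize}
An integral surface $D\subset W$ is a divisor on some component $Y$ of $\cY_k$, and has a class $[D]\in\rH^4_W(\cY,\Z_p(2))$. The degree $D\cdot\cC$ of $\theta^*[D]$ is the degree of $\theta^*\cO_Y(D)$ on the divisor $\theta^{-1}Y$. A \emph{vertical cycle} is an integral combination of such surfaces.

\begin{proposition}\label{pr:eigen}
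Let $z$ be a vertical cycle that is fixed by $\Phi$ and on which $\TT$ acts by $\lambda$. Let $d\in\Z$ and $R\in\Z[t]$ be such that
\begin{enumerate}
\item $d[z]$ maps to zero in $\rH^4_W(\cY_k,\Lambda(2))$;
\item $R(\Phi)$ annihilates $\rH^3_W(\cY_k,\Lambda(2))$.
\end{enumerate}
Then there is a class $x\in\rH^3(X,\Lambda(2))$ on which $\TT$ acts by $\lambda$, and such that
\[\int_{\cC_L}\theta^*x=\pm\,d\,R(1)\,(z\cdot\cC).\]
\end{proposition}

\begin{proof}
Let $i$ and $j$ be the inclusions of the special and generic fibers. The triangle $i^!\Lambda\to\Lambda\to i^*\mathrm Rj_*\Lambda$ gives an exact sequence, equivariant for $\TT$ and $\Phi$:
\[\rH^3_W(\cY_k,\Lambda(2))\to\rH^3_W(\cY_k,i^*\mathrm Rj_*\Lambda(2))\xrightarrow{\partial}\rH^4_W(\cY,\Lambda(2))\to\rH^4_W(\cY_k,\Lambda(2)).\]
By (1) there is $x_0$ with $\partial x_0=d[z]$. For $t\in\TT$, the class $(t-\lambda(t))x_0$ comes from the first term, so it is killed by $R(\Phi)$. Thus $\TT$ acts on $x_1=R(\Phi)x_0$ by $\lambda$, and $\partial x_1=dR(1)[z]$. Let $x$ be the image of $x_1$ in $\rH^3(\cY_k,i^*\mathrm Rj_*\Lambda(2))=\rH^3(X,\Lambda(2))$. The formula holds because $\partial$ commutes with $\theta^*$, and $\int_{\cC_L}=\pm\deg\circ\,\partial$.
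\end{proof}

Cup product with a class $x\in\rH^3(X,\Lambda(2))$ defines a $\rG_L$-equivariant map
\[f_x\colon\rH^3(X_{\overline L},\Z_p(2))\to\Lambda(1).\]
Let $\Theta$ be a $1$-cycle on $X$ with trivial class in $\rH^4(X_{\overline L},\Z_p(2))$, and let $\AJ(\Theta)$ be its Abel--Jacobi class in $\rH^1(L,\rH^3(X_{\overline L},\Z_p(2)))$. The Hochschild--Serre spectral sequence is multiplicative, so
\begin{equation}\label{eq:aj}
f_{x*}\AJ(\Theta)=\pm\int_X\mathrm{cl}(\Theta)\cup x\qquad\text{in }\rH^1(L,\Lambda(1))=\Lambda.
\end{equation}

\section{A reciprocity law on Hilbert threefolds}\label{ss:3}

From here until \S\ref{ss:proof}, we assume that $L(0,\sM(E))\neq0$ and that we are in one of two cases.
\begin{itemize}
\item The \emph{generic case}: $E$ is not a $\Q$-curve.
\item The \emph{base change case}: $E=E_0\otimes F$ for an elliptic curve $E_0/\Q$ without CM.
\end{itemize}

\subsection{Admissible elements and the reciprocity law}\label{ss:setup}

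Put
\[\bG=\{(g_1,g_2,g_3)\in\GL_2^3\mid\det g_1=\det g_2=\det g_3\}\rtimes S_3.\]
The action of $\rG_\Q$ on $\bigoplus_jT_p(E^{\sigma_j})$, written in symplectic bases, is a homomorphism $\varrho\colon\rG_\Q\to\bG(\Z_p)$ with common determinant $\varepsilon$. Let $\rho$ be the representation of $\rG_F$ on $T_pE$. Put
\[\rT=\Bigl(\bigotimes\nolimits_jT_p(E^{\sigma_j})\Bigr)(-1),\qquad\rV=\rT\otimes\Q_p=\sM(E)_p.\]
The Weil pairings give a perfect pairing $\langle\;,\;\rangle\colon\rT\times\rT\to\Z_p(1)$.

In the generic case the three conjugates of $E$ are pairwise non-isogenous over $\overline\Q$, since $\rG_\Q$ permutes the three pairs transitively. By \cite{Ser72,Fal83} and Goursat's lemma, $\varrho$ has open image, and $\rV$ is absolutely irreducible. In the base change case we use the same basis three times. Then $\varrho(\rG_{\TF})$ is open in the diagonal $\GL_2(\Z_p)$, and
\begin{equation}\label{eq:split}
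\rV=\rV'\oplus\rV'',\qquad\rV'=(\Sym^3V_pE_0)(-1),\qquad\rV''=V_pE_0\otimes\varsigma,
\end{equation}
where $\Ind_F^\Q\mathbf 1=\mathbf 1\oplus\varsigma$. In both cases $\rV$ is semisimple.

\begin{definition}\label{de:admissible}
Let $\tau\in\rG_\Q$ and $u=\varepsilon(\tau)$. We say that $\tau$ is
\begin{itemize}
\item of \emph{type I} if it is a $3$-cycle and $1$ is an eigenvalue of $\rho(\tau^3)$;
\item of \emph{type II} if it is a transposition in $\rG_F$ and $\rho(\tau)$ has an eigenvalue $\epsilon\in\{\pm1\}$;
\item \emph{admissible} if it is of type I or II, $u$ is not a root of unity, and $1$ is a simple root of the characteristic polynomial of $\tau$ on $\rV$.
\end{itemize}
\end{definition}

In type II, let $\alpha,\beta$ be the eigenvalues of $\tau^2$ on $T_p(E^{\sigma_2})$, so that $\alpha\beta=u^2$, and put $b=\alpha+\beta$. The eigenvalues of $\tau$ on $\rV$ are
\begin{equation}\label{eq:eigenvalues}
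\text{I: }\ \{u^2,u^{-1}\}\cup u\mu_3\cup\mu_3,\qquad\qquad\text{II: }\ \{\epsilon,\epsilon u\}\cdot\{\alpha/u,\beta/u,1,-1\}.
\end{equation}
So if $u$ is not a root of unity, the last condition of the definition is automatic in type I, and means $\epsilon b\notin\{2u,1+u^2\}$ in type II.

By \cite[Theorem 1.1]{PSP08}, the nonvanishing of $L(0,\sM(E))$ yields a quaternion algebra $B$ over $\Q$, and a vector $\phi$ in the Jacquet--Langlands transfer of $\Pi$ to $B_F^\times$, whose period along $B^\times$ is nonzero. The algebra $B$ is definite because the weights $(2,2,2)$ are balanced \cite{Pra90}.

Fix maximal orders $\cO^\flat\subset B$ and $\cO\subset B_F$ with $\cO^\flat\subset\cO$. Let $N$ be an integer divisible by $6p$, by the discriminants of $F$ and $B$, and by the conductor of $E$. Let $K^\flat\subset\widehat\cO^{\flat\times}$ and $K\subset\widehat\cO^\times$ be the principal congruence subgroups of level $N$, and put
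\[\cS^\flat=B^\times\backslash\widehat B^\times/K^\flat,\qquad\cS=B_F^\times\backslash\widehat B_F^\times/K.\]
We take $N$ so divisible that $\phi$ is a function on $\cS$. The Hecke eigenvalues $a_\fq$ of $\Pi$ are rational, so we may choose $\phi$ with values in $\Z$ and
\[\cJ(\phi)\coloneqq\sum_{y\in\cS^\flat}\phi(y)\neq0.\]
We also fix a prime $q_0\nmid N$ that splits completely in $F$.

For a prime $\ell\nmid N$, let $B'$ be the quaternion algebra obtained from $B$ by changing the invariants at $\ell$ and $\infty$. We identify $B'$ with $B$ away from these places, and choose maximal orders $\cO'^\flat\subset\cO'$ of $B'$ and $B'_F$ that agree with $\cO^\flat$ and $\cO$ away from $\ell$. Let $X^\flat$ and $X$ be the Shimura curve and the Shimura threefold of $B'^\times$ and $B_F'^\times$, of principal level $N$. They are smooth and projective over $\Q$. The dependence on $\ell$ is omitted from the notation.

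They have projective models $\cX^\flat$ and $\cX$ over $\Z[1/N]$. The scheme $\cX$ is the coarse moduli scheme of abelian sixfolds with a level structure and an action of $\cO'$ satisfying the determinant condition; see \cite{Zin82} and \cite[Appendix B]{Liu19}. As $N\geq3$, it is the quotient of a finite union of fine PEL moduli schemes by a free action of a finite group. The functor $A\mapsto\cO'\otimes_{\cO'^\flat}A$ gives a morphism $\theta\colon\cX^\flat\to\cX$.

Let $\TT$ be the $\Z_p$-algebra generated by the Hecke operators $T_\fq$ and $S_\fq^{\pm1}$ for $\fq\nmid N\ell$. Define $\lambda\colon\TT\to\Z_p$ by $\lambda(T_\fq)=a_\fq$ and $\lambda(S_\fq)=1$. This character is invariant under transposition of correspondences.

\begin{definition}
Let $\tau$ be admissible. A prime $\ell\nmid Nq_0$ is a \emph{$(\tau,n)$-prime} if $\varrho(\Frob_\ell)=\varrho(\tau)$ in $\bG(\Z/p^n)$ for some choice of $\Frob_\ell$.
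\end{definition}

\begin{theorem}\label{th:reciprocity}
Let $\tau$ be admissible. There is a nonzero $\delta\in\Z_p$ with the following property. For every $n$ and every $(\tau,n)$-prime $\ell$, there is a class $x\in\rH^3(X_L,\Lambda(2))$ on which $\TT$ acts by $\lambda$, and such that
\[\int_{X^\flat_L}\theta^*x=\pm\,\delta\cdot\cJ(\phi).\]
\end{theorem}

We prove this in \S\ref{ss:inert} for type I and in \S\ref{ss:partial} for type II.

\subsection{The supersingular locus}\label{ss:ss}

A point of $\cX^\flat(k)$ and its image in $\cX(k)$ are supersingular, with groups of self-quasi-isogenies $B^\times$ and $B_F^\times$. By \cite[Theorem 6.30]{RZ96}, applied to the PEL cover, the completion of $\cX_O$ along its supersingular locus is
\begin{equation}\label{eq:rz}
B_F^\times\backslash\bigl(\cM\times(\widehat B_F^{\,\ell})^\times/K^\ell\bigr).
\end{equation}
Here $\cM=\prod_{\fl\mid\ell}\cM_\fl$ is the Rapoport--Zink space of $\ell$-divisible groups with $\cO'$-action. The curve $\cX^\flat_O$ is uniformized in the same way by Drinfeld's space $\cM^\flat$. These descriptions are compatible with $\theta$ and with Hecke correspondences. Since $N\geq3$, an element of $B_F^\times$ that stabilizes an irreducible component in \eqref{eq:rz} is a central unit and acts trivially.

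Let $\fl\mid\ell$ have odd degree $f$, and let $\varpi$ be a uniformizer of $\cO'_\fl$ with $\varpi^2=\ell$. The covariant Dieudonn\'e module of a point of $\cM_\fl$ is graded:
\[D=\bigoplus_{j\in\Z/2f}D_j,\qquad\mathtt V\colon D_{j+1}\to D_j,\qquad\varpi\colon D_j\to D_{j+f}.\]
Let $X^+$ (resp.\ $X^-$) be the locus in the special fiber where $\varpi$ kills the even (resp.\ odd) part of the Lie algebra. On $X^+$ the lattice $D_0$ is stable under the slope zero operator $(\mathtt V^{-1}\varpi)^f$, and on $X^-$ the lattice $\mathtt VD_1$ is. Taking invariants, we see that the components of either locus in $\cM_\fl$ are indexed by the lattices in $F_\fl^2$. A $+$ component and a $-$ component meet exactly when the second lattice has colength one in the first, and then they meet in one point.

The same holds for $\cM^\flat$. So $\cX^\flat_k=X^{\flat+}\cup X^{\flat-}$, where each of $X^{\flat\pm}$ is a disjoint union of projective lines $X^{\flat\pm}_y$ indexed by $y\in\cS^\flat$, and each line contains $\ell+1$ nodes. On lattices, $\theta$ is extension of scalars.

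Finally, put $m=6\,|(\Z/N)^\times|$ and $\Phi=\Frob_\ell^m$. Note that $m$ does not depend on $\ell$. On superspecial points $\Frob_\ell^2$ acts by multiplying the level structure by $\ell$. Hence \emph{$\Phi$ fixes every superspecial point}.

\subsection{Inert primes}\label{ss:inert}

Let $\tau$ be of type I. Then $\fl=\ell O_F$ is prime, and
\begin{equation}\label{eq:congI}
\ell\equiv u,\qquad a_\fl\equiv\ell^3+1\pmod{p^n}.
\end{equation}
The scheme $\cX_O$ is locally \'etale over $x_1y_1=x_2y_2=x_3y_3=\ell$, with $X^+$ and $X^-$ cut out by the ideals $I^+=(x_1,x_2,x_3)$ and $I^-=(y_1,y_2,y_3)$. Let $\cY$ be the blow-up of $I^+I^-$. This is the strictly semistable model of \cite[Definition B.39]{Liu19}, and $\Phi$ and the Hecke correspondences lift to it. On $\cY$, the ideals $I^\pm$ become those of the strict transforms $Y^\pm$ of $X^\pm$.

Let $\Gamma$ be the bipartite graph with vertex set $\cV=\cV^+\sqcup\cV^-$, where $\cV^\pm=\pi_0(X^\pm)$, and with edge set $(X^+\cap X^-)(k)$. We write $e^\pm\in\cV^\pm$ for the ends of an edge $e$, and $X_v$, $Y_v$ for the components indexed by $v$. By \S\ref{ss:ss} we have $\cV^\pm=\cS$, and the adjacency operators are $T_\fl$ and its transpose. We view $\phi$ as a function on $\cV$. For $i\in\Z/6$, put $\cV^i=\cV^+$ if $i$ is even and $\cV^i=\cV^-$ if $i$ is odd.

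The next two lemmas are due to Liu. His proofs use only \cite[Appendix B]{Liu19}, which applies to any neat level by the last remark there. Our $Y^i$ and $Z^i$ are his $Y^{i(i+1)(i+2)}$ and $Z^{i(i+1)(i+2)}$.

\begin{lem}[{\cite[Lemmas 3.7, 3.9, 3.10, Theorem B.29, Proposition B.41]{Liu19}}]\label{le:strata}
The special fiber $\cY_k$ is the union of smooth divisors $Y^+$, $Y^-$ and $Y^i$ for $i\in\Z/6$. We have $Y^i\cap Y^j=\emptyset$ unless $j-i\in\{0,\pm1\}$. Put $N^i=Y^{i-1}\cap Y^i$.
\begin{enumerate}
\item There is a morphism $\wp_i\colon Y^i\to Z^i$ to a smooth projective surface. It is an isomorphism on $N^i$, and finite radicial of degree $\ell$ on $N^{i+1}$.
\item For $v\in\cV$, the image $\sC^i_v=\wp_i(Y_v\cap Y^i)=\wp_i(Y_v\cap N^i)$ is a projective line. The curve $\sC^i=\bigcup_v\sC^i_v$ is nodal with dual graph $\Gamma$. The self-intersection of $\sC^i_v$ is $-2\ell$ for $v\in\cV^i$, and $-2\ell^2$ for $v\in\cV^{i+1}$.
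\item $Y^i$ is the blow-up of a $\PP^1$-bundle over $Z^i$ along sections over the curves $\sC^i_v$ with $v\in\cV^{i+1}$. The exceptional divisors are $\sE^i_v=Y_v\cap Y^i$. For every $v\in\cV$ put $\sF^i_v=\wp_i^*\sC^i_v$. If $v\in\cV^i$, then $\sF^i_v=Y_v\cap Y^i$.
\item We have $X_v\simeq(\PP^1)^3$, with coordinates $b_j$ for $j\in\Z/3$. The three surfaces $b_{j+1}=b_j^\ell$ meet in pairs along three rational curves, and their $\ell^3+1$ common points are the edges at $v$. One obtains $Y_v$ by blowing up these points and then these curves. The surfaces become the three $\sF^i_v$ with $v\in\cV^i$, the curves give the three $\sE^i_v$, and the point $e$ gives a connected component $\sH_e$ of $Y^+\cap Y^-$.
\end{enumerate}
\end{lem}

For two of the cycles $\sF^i_v,\sE^i_v,\sH_e$, let $[D,D']$ be \emph{minus} their intersection number on $\cY$.

\begin{lem}[{\cite[Lemmas 3.16--3.19]{Liu19}}]\label{le:numbers}
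The nonzero values of the symmetric pairing $[\;,\;]$ are given by the following rules.
\begin{enumerate}
\item $[\sF^i_v,\sF^i_w]=(\ell+1)\,\sC^i_v\cdot\sC^i_w$, $\ [\sF^i_v,\sE^i_w]=\sC^i_v\cdot\sC^i_w$, and $[\sE^i_v,\sE^i_v]=-(\ell^3+1)$.
\item For $D\in\{\sF^{i-1}_v,\sE^{i-1}_v\}$ and $D'\in\{\sF^i_w,\sE^i_w\}$, we have $[D,D']=-\mu\,\sC^i_v\cdot\sC^i_w$. Here $\mu=\ell$ if $D=\sF^{i-1}_v$ with $v\in\cV^i$, and $\mu=1$ otherwise.
\item $[\sH_e,\sH_e]=-2$, and $[\sH_e,\sE^i_v]=1$ if $v$ is an end of $e$.
\end{enumerate}
\end{lem}

We apply Proposition \ref{pr:eigen} with $W=Y^+\cup Y^-\cup\bigcup_i\wp_i^{-1}\sC^i$. By Lemma \ref{le:strata}, $W\cap Y^i=\wp_i^{-1}\sC^i$, and $W$ contains all strata of $\cY_k$ other than the $Y^i$ and the $N^i$. Put
\begin{align*}
z_1&=\sum_i\sum_{v\in\cV^i}\phi(v)\sF^i_v,&z_2&=\sum_i\sum_{v\in\cV^{i+1}}\phi(v)\sF^i_v,\\
z_3&=\sum_i\sum_{v\in\cV^{i+1}}\phi(v)\sE^i_v,&z_4&=\sum_e(\phi(e^+)+\phi(e^-))\sH_e,
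\end{align*}
and
\begin{equation}\label{eq:cycle}
z=2(\ell^2+1)z_1+2(\ell+1)z_2+2(\ell-1)^2z_3+3(\ell-1)^2z_4.
\end{equation}
The algebra $\TT$ acts on $z$ by $\lambda$. The edges of $\Gamma$ are superspecial points, so $\Phi$ acts trivially on $\Gamma$ and fixes $z$.

\begin{lem}\label{le:numerical}
We have $[z,D]\equiv0\bmod p^n$ for each of the cycles $D=\sF^i_v,\sE^i_v,\sH_e$.
\end{lem}

\begin{proof}
For $D=\sH_e$, the numbers $[z_j,D]$ are $0,0,3,-2$ times $\phi(e^+)+\phi(e^-)$, so $[z,D]=0$. Now write $a=a_\fl$. By Lemma \ref{le:numbers}, the numbers $[z_j,D]$ are $\phi(v)$ times the entries of a row of
\[\begin{pmatrix}
-2\ell(\ell+1)-2a&(\ell+1)a+4\ell^2&a+2\ell+2\ell^2&0\\
(\ell+1)a+4\ell^2&-2\ell^2(\ell+1)-2\ell a&-2\ell^2-(\ell+1)a&0\\
a+2\ell+2\ell^2&-2\ell^2-(\ell+1)a&-(\ell^3+1)-2a&\ell^3+1+a
\end{pmatrix}.\]
The three rows correspond to $\sF^i_v$ with $v\in\cV^i$, to $\sF^i_v$ with $v\in\cV^{i+1}$, and to $\sE^i_v$. For $a=\ell^3+1$, this matrix kills the vector of coefficients in \eqref{eq:cycle}, identically in $\ell$. To check this, note that for this value of $a$ the first two entries of the last row are $(\ell+1)(\ell^2+\ell+1)$ and $-(\ell^2+1)(\ell^2+\ell+1)$, and the first two diagonal entries are $-2(\ell+1)(\ell^2+1)$ and $-2\ell(\ell+1)(\ell^2+1)$. The lemma follows from \eqref{eq:congI}.
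\end{proof}

\begin{proof}[Proof of Theorem \ref{th:reciprocity} for type I]
We use the spectral sequence of the cover of $\cY_k$ by its components:
\begin{equation}\label{eq:mv}
\mathrm E_1^{r,s}=\rH^s_W(Y^{(r)},\Lambda(2))\Rightarrow\rH^{r+s}_W(\cY_k,\Lambda(2)),
\end{equation}
where $Y^{(r)}$ is the disjoint union of the $(r+1)$-fold intersections.

\emph{Step 1: the image of $[z]$ in $\mathrm E_1^{0,4}$ is killed by $(\ell^3+1)(\ell^3-1)^2$.} The group $\rH^4(Y_v,\Lambda(2))$ is dual to $\mathrm{Pic}(Y_v)\otimes\Lambda$. The three surfaces in Lemma \ref{le:strata} (4) have classes $h_{j+1}+\ell h_j$, where the $h_j$ are the standard generators of $\mathrm{Pic}(X_v)$. So the cycles of Lemma \ref{le:numerical} that lie on $Y_v$ span a subgroup of index $\ell^3+1$ in $\mathrm{Pic}(Y_v)$. Hence $\ell^3+1$ kills the restriction of $[z]$ to $Y_v$.

Next let $\zeta\in\rH^4_W(Y^i,\Z_p(2))$ be the restriction of $[z]$ to $Y^i$. By the formulae for a $\PP^1$-bundle with a section and for a blow-up, the reduction of $\zeta$ modulo $p^n$ is determined by the reductions of
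\[(\zeta\cdot\sE^i_v)_v,\qquad\zeta|_{N^i}\in\rH^4_{\sC^i}(Z^i,\Z_p(2))=\rH_0(\Gamma,\Z_p),\qquad\wp_{i*}\zeta=\sum_v\psi(v)\sC^i_v\in\rH^2_{\sC^i}(Z^i,\Z_p(1)).\]
The first is zero modulo $p^n$ by Lemma \ref{le:numerical}. On the other two, $\TT$ acts by $\lambda$. By strong multiplicity one, $T_\fl$ and its transpose act by $a_\fl$ on every function on $\cS$ on which $\TT$ acts by $\lambda$. The Hasse bound gives $a_\fl^2\neq(\ell^3+1)^2$. So $\lambda$ occurs neither in $\rH^0(\Gamma,\Q_p)$ nor in its dual, and $\zeta|_{N^i}=0$.

Let $\psi',\psi''$ be the restrictions of $\psi$ to $\cV^i$ and $\cV^{i+1}$, viewed as functions on $\cS$. The congruences $\zeta\cdot\sF^i_v\equiv0$ say that
\[-2\ell\psi'+a_\fl\psi''\equiv a_\fl\psi'-2\ell^2\psi''\equiv0\pmod{p^n}.\]
Thus $\psi\bmod p^n$ is killed by $a_\fl^2-4\ell^3\equiv(\ell^3-1)^2$.

\emph{Step 2: the odd rows.} The strata contained in $W$ have no cohomology in odd degree, and $\rH^1_W$ vanishes on the other strata. So $\mathrm E_1^{r,1}=0$. The row $s=3$ reduces to the map
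\[\bigoplus_i\rH^3_W(Y^i,\Lambda(2))\to\bigoplus_i\rH^3_W(N^i,\Lambda(2)).\]
On both sides, $\wp_i^*$ identifies the $i$-th summand with $\rH^3_{\sC^i}(Z^i,\Lambda(2))=\rH_1(\Gamma,\Lambda)$. The map $\mathbf f\colon Z^i\simeq N^i\to Z^{i-1}$ is a homeomorphism of degree $\ell$ that induces the identity on $\Gamma$. So $\mathbf f_*=1$ on $\rH_1(\Gamma,\Lambda)$, and $\mathbf f_*\mathbf f^*=\ell$ gives $\mathbf f^*=\ell$. The differential is therefore $(c_i)\mapsto(\pm(c_i-\ell c_{i-1}))$. Its kernel and its cokernel are killed by $\ell^6-1$.

\emph{Step 3: the action of $\Phi$.} Since $\Phi$ fixes all edges, the description in Lemma \ref{le:strata} (4) holds over $\FF_{\ell^m}$. So $\Phi$ fixes every component of every stratum contained in $W$, and acts trivially on its Picard group. Also, $\rH^2_W(N^i,\Lambda(1))$ is freely generated by the curves $\sC^i_v$. Hence $\Phi$ acts by $\ell^m$ on $\mathrm E_1^{1,2}$ and $\mathrm E_1^{2,2}$, and by $\ell^{2m}$ on $\mathrm E_1^{3,0}$.

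As $\Phi$ fixes $z$, Steps 1--3 show that the hypotheses of Proposition \ref{pr:eigen} hold with
\[d=(\ell^3+1)(\ell^3-1)^2(\ell^6-1)(\ell^m-1),\qquad R(t)=(\ell^6-1)(t-\ell^m)(t-\ell^{2m}).\]

\emph{Step 4: intersection with the curve.} At $\ell$, the morphism $\theta$ replaces the Lie algebra by its tensor product with $O_F$. So $I^\pm$ pulls back to the invertible ideal of $X^{\flat\pm}$. Hence $\theta$ lifts to $\cX^\flat_O\to\cY$, with $\theta^{-1}Y^\pm=X^{\flat\pm}$. These two divisors add up to the whole special fiber, so $\theta^{-1}Y^i=\emptyset$. Thus only $z_4$ meets the curve, and $\sH_e\cdot\cX^\flat_O$ is the number of nodes that map to $e$. Each of the lines $X^{\flat\pm}_y$ contains $\ell+1$ nodes, whence
\[z\cdot\cX^\flat_O=6(\ell-1)^2(\ell+1)\cJ(\phi).\]
Take for $\delta$ the value at $\ell=u$ of the polynomial $6(\ell-1)^2(\ell+1)\,d\,R(1)$. It is nonzero because $u$ is not a root of unity.
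\end{proof}

\subsection{Primes with two factors}\label{ss:partial}

Let $\tau$ be of type II. Then $\ell O_F=\fl_1\fl_2$ with $\fl_j$ of degree $j$, and
\begin{equation}\label{eq:congII}
\ell\equiv u,\qquad a_{\fl_1}\equiv\epsilon(\ell+1),\qquad a_{\fl_2}\equiv b\pmod{p^n}.
\end{equation}
The algebra $B'_F$ is ramified at $\fl_1$ and split at $\fl_2$. The $\ell$-divisible group of a point of $\cX$ is $\mathcal G_1\times\mathcal G_2^2$. Here $\mathcal G_1$ is a special formal module in the sense of Drinfeld, and $\mathcal G_2$ has height $4$ and an action of $\Z_{\ell^2}$ of signature $(1,1)$. The deformation space of $\mathcal G_2$ is smooth. By the Serre--Tate theorem, $\cY\coloneqq\cX_O$ is strictly semistable, with special fiber $X^+\cup X^-$. Moreover $\cM=\cM^\flat\times\cM_{\fl_2}$.

The space $\cM_{\fl_2}$ also uniformizes the supersingular locus of a Hilbert modular surface at an inert prime, so its geometry is known \cite{BG99,TX19}. Let $D_0\oplus D_1$ be the Dieudonn\'e module of $\mathcal G_2$. The reduced locus is the union of two smooth divisors of the special fiber, on which $D_0$, respectively $\mathtt VD_1$, is stable under $\ell\mathtt V^{-2}$. They are disjoint unions of projective lines $P^+_w$, respectively $P^-_w$, indexed by the lattices $w\subset\Q_{\ell^2}^2$. Each line has self-intersection $-2\ell$. The lines $P^+_w$ and $P^-_{w'}$ meet exactly when $w'$ has colength one in $w$, and then they meet transversally in one point.

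The first component of $\theta\colon\cM^\flat\to\cM^\flat\times\cM_{\fl_2}$ is the identity. By Morita equivalence, the second component restricts the quaternionic action to $\Z_{\ell^2}$. It is a closed immersion, since the condition that $\varpi$ be an endomorphism is closed. As $(\mathtt V^{-1}\varpi)^2=\ell\mathtt V^{-2}$, it maps the $\pm$ line indexed by a lattice $v\subset\Q_\ell^2$ isomorphically onto $P^\pm_{v\otimes\Z_{\ell^2}}$.

\begin{proof}[Proof of Theorem \ref{th:reciprocity} for type II]
Let $W\subset\cY_k$ be the image of $\cM^\flat_k\times\bigsqcup_wP^+_w$ under \eqref{eq:rz}; it is the zero locus of a partial Hasse invariant. Then
\[W\cap X^\pm=\bigsqcup_{y\in\cS}D^\pm_y,\qquad D^\pm_y\simeq\PP^1\times P^+_w.\]
The curve $W\cap X^+\cap X^-$ is a disjoint union of fibers $\mathrm{pt}\times P^+_w$, and $\ell+1$ of them lie on each $D^\pm_y$. Each of these fibers contains superspecial points, so it is fixed by $\Phi$. Put
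\[z=\sum_{y\in\cS}\phi(y)(D^+_y+\epsilon D^-_y).\]
It is fixed by $\Phi$, and $\TT$ acts on it by $\lambda$.

By purity, the terms of \eqref{eq:mv} are $\mathrm E_1^{r,s}=\rH^{s-2}(W\cap Y^{(r)},\Lambda(1))$ with $r\in\{0,1\}$. They vanish for odd $s$. Hence $\rH^3_W(\cY_k,\Lambda(2))$ is a quotient of $\mathrm E_1^{1,2}$ and is killed by $\Phi-\ell^m$, while $\rH^4_W(\cY_k,\Lambda(2))$ injects into $\mathrm E_1^{0,4}$. Since $\cO(X^+)\simeq\cO(-X^-)$, the component of $[z]$ in $\rH^2(D^+_y,\Lambda(1))$ is
\[\bigl(\epsilon a_{\fl_1}-(\ell+1)\bigr)\,\phi(y)\,[\mathrm{pt}\times P^+_w].\]
The component on $D^-_y$ is $\epsilon$ times the same expression. Both vanish by \eqref{eq:congII}. So Proposition \ref{pr:eigen} applies with $d=1$ and $R(t)=t-\ell^m$.

We have $\theta^{-1}X^\pm=X^{\flat\pm}$. Let $y_0\in\cS^\flat$. By the description of $\theta$ above, the divisor $\sum\phi(y)D^+_y$ of $X^+$ has degree $-2\ell\phi(y_0)$ on $X^{\flat+}_{y_0}$, and the divisor $\sum\phi(y)D^-_y$ of $X^-$ has degree $a_{\fl_2}\phi(y_0)$ on $X^{\flat-}_{y_0}$. Therefore
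\[z\cdot\cX^\flat_O=(\epsilon a_{\fl_2}-2\ell)\cJ(\phi).\]
We take $\delta=(1-u^m)(\epsilon b-2u)$, which is nonzero because $\tau$ is admissible.
\end{proof}

\subsection{Torsion in cohomology}

The second part of the next lemma is a form of the generic vanishing theorem (compare \cite{CT23}) that needs no localization, and hence no hypothesis on $p$. The first part is the usual congruence relation \cite{BL84,Nek18}.

\begin{lem}\label{le:torsion}
Let $q\nmid N\ell$ be a prime with $qO_F=\fq_1\fq_2\fq_3$.
\begin{enumerate}
\item The geometric Frobenius at $q$ acts on $\rH^\bullet(X_{\overline\Q},\Z_p)$ as a product $\varphi_1\varphi_2\varphi_3$ of commuting $\TT$-linear automorphisms with $\varphi_j^2-T_{\fq_j}\varphi_j+qS_{\fq_j}=0$.
\item The operator $t_q=\prod_j\bigl(T_{\fq_j}^2-(q+1)^2S_{\fq_j}\bigr)$ annihilates $\rH^r(X_{\overline\Q},\Z_p)$ for $r\neq3$, and the torsion of $\rH^3(X_{\overline\Q},\Z_p)$. Moreover $\lambda(t_q)\neq0$.
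\end{enumerate}
\end{lem}

\begin{proof}
We work on the smooth projective variety $\overline X=\cX\otimes\overline\FF_q$, with coefficients in any finite quotient of $\Z_p$. Let $\varphi_j$ be the partial Frobenius, which divides an abelian variety by the $\fq_j$-part of the kernel of Frobenius. It is finite radicial of degree $q$. The reduction of the correspondence $T_{\fq_j}$ is the sum of the graph of $\varphi_j$ and of its transpose composed with $S_{\fq_j}$. This gives (1), and hence
\begin{equation}\label{eq:factor}
T_{\fq_j}^2-(q+1)^2S_{\fq_j}=\varphi_j^{-2}(\varphi_j^2-S_{\fq_j})(\varphi_j^2-q^2S_{\fq_j}).
\end{equation}

Let $\Delta_j\subset\overline X$ be the reduced locus where the $\fq_j$-divisible group is supersingular. On $\Delta_j$ we have $\varphi_j^2=S_{\fq_j}$ as morphisms. The union $\Delta=\bigcup_j\Delta_j$ is stratified by $\Delta_1$, $\Delta_2\setminus\Delta_1$ and $\Delta_3\setminus(\Delta_1\cup\Delta_2)$, and these strata are stable under all the $\varphi_j$ and $S_{\fq_j}$. So $\prod_j(\varphi_j^2-S_{\fq_j})$ annihilates $\rH^\bullet(\Delta)$.

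Now $\Delta$ is the zero locus of the Hasse invariant, a section of an ample bundle, so its complement is smooth and affine. Thus $\rH^r(\overline X)\to\rH^r(\Delta)$ is injective for $r\leq2$. By \eqref{eq:factor}, $t_q$ annihilates $\rH^r(\overline X)$ for $r\leq2$, and by Poincar\'e duality also for $r\geq4$. The torsion of $\rH^3(\overline X,\Z_p)$ is a quotient of $\rH^2$ with finite coefficients, so it is annihilated too. Finally $\lambda(t_q)\neq0$ by the Hasse bound.
\end{proof}

\subsection{The Galois action}

Let $\rM$ be the torsion-free quotient of $\rH^3(X_{\overline\Q},\Z_p(2))$, and put $\overline\rM=\rM\otimes_{\TT,\lambda}\Lambda$. We use the following known description:
\begin{equation}\label{eq:decomposition}
\rM\otimes\overline\Q_p\simeq\bigoplus_{\Pi'}\bigl(\otimes\Ind_F^\Q\rho_{\Pi'}\bigr)(2)^{\oplus m(\Pi')}.
\end{equation}
Here $\Pi'$ runs over the cuspidal representations of parallel weight $2$ that contribute to $X$, and $\rho_{\Pi'}$ is the cohomologically normalized Galois representation of $\Pi'$. The algebra $\TT$ acts on each summand by the Hecke eigenvalues of $\Pi'$. Up to semisimplification this is due to Langlands \cite{Lan79} (see also \cite{BL84}), and the semisimplicity is the main result of \cite{Nek18}.

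Let $\cR$ be the image of $\Z_p[\rG_\Q]$ in $\End(\rT)$.

\begin{proposition}\label{pr:galois}
There is an integer $c_1\geq0$, independent of $n$ and $\ell$, such that the action of $\Z_p[\rG_\Q]$ on $p^{c_1}\overline\rM$ factors through $\cR$.
\end{proposition}

This replaces the theorem of Boston, Lenstra and Ribet \cite{BLR91}, and it allows $\rV$ itself to be reducible. Step 2 of the proof adapts Nekov\'a\v r's semisimplicity argument \cite{Nek18}.

\begin{proof}
\emph{Step 1: two relations on $\overline\rM$.} For a class function $\chi$, let $\mathrm{CH}_\chi(g_1,\dots,g_8)$ be the full polarization of the Cayley--Hamilton identity for $8\times8$ matrices, with $\chi$ in place of the trace. It has integer coefficients. The trace of a Frobenius element on a summand of \eqref{eq:decomposition} is given by a universal element of $\TT$, whose image under $\lambda$ is its trace on $\rV$. By \eqref{eq:decomposition}, the Chebotarev density theorem and continuity,
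\begin{equation}\label{eq:R1}
\mathrm{CH}_{\tr\rV}(g_1,\dots,g_8)=0\quad\text{on }\overline\rM,\qquad g_1,\dots,g_8\in\rG_\Q.
\end{equation}

For $g\in\rG_{\TF}$, let $Q_g$ be the characteristic polynomial of $g$ on $\rV$ in the generic case, and on $\rV'$ in the base change case. It is an algebraic function of $\varrho(g)$, and it is separable for generic $\varrho(g)$. We claim that
\begin{equation}\label{eq:R2}
8!\,Q_g(g)=0\quad\text{on }\overline\rM,\qquad g\in\rG_{\TF}.
\end{equation}
In the generic case this is a special case of \eqref{eq:R1}. In the base change case it suffices to treat the geometric Frobenius at a prime $q$ as in Lemma \ref{le:torsion}. On $\overline\rM$, the three $\varphi_j$ satisfy the same equation $t^2-at+q=0$, with $a=a_q(E_0)$. The universal ring generated by three commuting solutions is free and generically \'etale over the polynomial ring $\Z[a,q]$. At each geometric point, $\varphi_1\varphi_2\varphi_3$ is a root of the symmetric cube of this quadratic polynomial. So the same holds in the universal ring, which proves the claim.

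\emph{Step 2: the relations in characteristic zero.} Choose $g_1,\dots,g_r\in\rG_\Q$ whose images topologically generate the compact $p$-adic Lie group $\varrho(\rG_\Q)$. Let $\mathcal F$ be the abstract free group on $\gamma_0,\dots,\gamma_r$. Map it to $\bG(\Z_p)$ by $\gamma_0\mapsto1$ and $\gamma_j\mapsto\varrho(g_j)$ for $j\geq1$. Let $\mathcal F_0$ be the kernel of $\mathcal F\to S_3$, and let $I$ be the kernel of the surjection $\Z_p[\mathcal F]\to\cR$. Let $J\subset I$ be the two-sided ideal generated by the left sides of \eqref{eq:R1}, for elements of $\mathcal F$, and of \eqref{eq:R2}, for elements of $\mathcal F_0$. We claim that $J\otimes\Q_p=I\otimes\Q_p$.

Put $A=\Q_p[\mathcal F]/(J\otimes\Q_p)$, and let $\mathfrak n\subset A$ be the image of $I\otimes\Q_p$. By \eqref{eq:R1}, every $a\in\mathfrak n$ satisfies $a^8=0$. So $\mathfrak n$ is nilpotent by the Nagata--Higman theorem. The quotient $A/\mathfrak n=\cR\otimes\Q_p$ is semisimple. If $\mathfrak n\neq0$, then the left module $\mathfrak n/\mathfrak n^2$ has a simple quotient, and pushing out $A/\mathfrak n^2$ gives a finite dimensional $A$-module that is not killed by $\mathfrak n$. So it suffices to show that every finite dimensional $A$-module $U$ is semisimple.

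We extend scalars to $\overline\Q_p$. Let $\mathbf L$ and $\mathbf H$ be the identity components of the Zariski closures of $\mathcal F$ in $\bG$ and in $\bG\times\GL(U)$. Thus $\mathbf L$ is either $\bG^\circ$ or the diagonal $\GL_2$. The constituents of $U$ occur in $\rV$, so the kernel $\mathbf N$ of $\mathbf H\to\mathbf L$ is unipotent. Choose a Levi decomposition $\mathbf H=\mathbf L\ltimes\mathbf N$. The center of $\mathbf L$ acts on $\rV$, hence on $U$, by scalars. So $\mathrm{Lie}\,\mathbf N\subset\End(U)$ is a representation of a product of copies of $\mathrm{PGL}_2$.

If $\mathbf N\neq1$, it follows that $\mathrm{Lie}\,\mathbf N$ contains an element $\nu\neq0$ fixed by a maximal torus of $\mathbf L$. Let $h$ be a generic element of this torus. Then $h\exp\nu$ is not semisimple on $U$. But \eqref{eq:R2} is a closed condition, so it holds on $\mathbf H$, and $h\exp\nu$ is annihilated by the separable polynomial $Q_h$. This is absurd. So $\mathbf H$ is reductive, $U$ is semisimple, and the claim is proved.

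\emph{Step 3: conclusion.} The algebra $\cR$ is finite and free over $\Z_p$, hence finitely presented. So $I$ is finitely generated as a two-sided ideal, and Step 2 gives $c'$ with $p^{c'}I\subset J$. Choose $c''$ such that $p^{c''}$ kills the torsion of $\End(\rT)/\cR$. Neither constant depends on $n$ or $\ell$.

Let $h\in\rG_\Q$ have trivial image in $\bG(\Z/p^n)$. Let $\mathcal F$ act on $\overline\rM$ through $\gamma_0\mapsto h$ and $\gamma_j\mapsto g_j$. By Step 1, $J$ acts by zero. So $\Z_p[\mathcal F]$ acts on $p^{c'}\overline\rM$ through $\cR$, and in particular $h$ acts trivially on it. The resulting $\cR$-module structure does not depend on $h$.

Every $g\in\rG_\Q$ can be written $g=wh$, with $w$ a word in the $g_j$ and $h$ as above. The images of $g$ and $w$ in $\cR$ differ by an element of $\cR\cap p^n\End(\rT)$, and $p^{c''}$ times such an element lies in $p^n\cR$. So $c_1=c'+c''$ has the required property.
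\end{proof}

\section{Bounding Selmer groups}\label{ss:4}

\subsection{Ramified classes}

\begin{proposition}\label{pr:classes}
Let $\tau$ be admissible. There are an integer $c$ and a finite extension $L_p/\Q_p$ with the following property. For every $n>c$ and every $(\tau,n)$-prime $\ell$, there is a class $\kappa\in\rH^1(\Q,\rT/p^n)$ such that
\begin{enumerate}
\item $\kappa$ is unramified outside $N\ell$;
\item the restriction of $\kappa$ to $\mathrm I_\ell$ is not killed by $p^{n-c}$;
\item as a $\rG_{L_p}$-module, the extension of $\Lambda$ by $\rT/p^n$ defined by $\kappa$ is a quotient of a lattice in a semistable representation whose Hodge--Tate weights are among those of $\rV$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $t=t_{q_0}$ and $\Theta=t\,\theta_*[X^\flat]$. By Lemma \ref{le:torsion}, $\Theta$ has trivial class in $\rH^4(X_{\overline\Q},\Z_p(2))$. Let $\kappa^0\in\rH^1(\Q,\rM)$ be the image of $\AJ(\Theta)$. It is unramified outside $N\ell$, because $\cX$ is smooth and proper there and $\Theta$ extends to $\cX$. We will take $\kappa=\psi_*\kappa^0$ for a $\rG_\Q$-equivariant map $\psi\colon\rM\to\rT/p^n$, so (1) will hold.

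Let $x$ be the class of Theorem \ref{th:reciprocity}, and put $f=\lambda(t)f_x=f_x\circ t$. By Lemma \ref{le:torsion}, $f$ kills the torsion. So it induces an $\mathrm I_\ell$-invariant map $f\colon\overline\rM\to\Lambda(1)\simeq\Lambda$. By \eqref{eq:aj} and the projection formula,
\begin{equation}\label{eq:residue}
f_*(\kappa^0|_{\mathrm I_\ell})=\pm\,\lambda(t)^2\,\delta\,\cJ(\phi)\qquad\text{in }\rH^1(\mathrm I_\ell,\Lambda(1))=\Lambda.
\end{equation}
Up to sign, the right side is the image of a fixed nonzero element of $\Z_p$.

Let $\rG_\Q$ act on $\cR^*=\Hom(\cR,\Z_p)$ by $(g\xi)(a)=\xi(ag)$. By Proposition \ref{pr:galois}, the formula $\Psi(y)(a)=f(a\cdot p^{c_1}y)$ defines a $\rG_\Q$-equivariant map $\Psi\colon\rM\to\cR^*/p^n$. Its composition with evaluation at $1$ is $p^{c_1}f$. The representation $\cR^*\otimes\Q_p$ is a quotient of $\End(\rV)^*\simeq\rV^{\oplus8}$. By semisimplicity we can fix an equivariant injection $\cR^*\to\rT^{\oplus8}$. The kernel of its reduction modulo $p^n$ is killed by a power of $p$ independent of $n$. By \eqref{eq:residue}, one of the eight resulting maps $\psi\colon\rM\to\rT/p^n$ satisfies (2), with $c$ independent of $n$ and $\ell$.

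For (3), note that the $\Pi'$ in \eqref{eq:decomposition} have nonzero vectors fixed by $K_p$, a group independent of $\ell$. So they have only finitely many inertial types above $p$. By local-global compatibility at $p$ \cite{Sai09}, there is one finite extension $L_p$ over which $\rV$ and all the $\rM\otimes\Q_p$ are semistable.

Let $\widetilde\rM$ be the extension of $\Z_p$ by $\rM$ defined by $\kappa^0$. Then $\widetilde\rM\otimes\Q_p$ embeds in $\rH^3((X\setminus|\Theta|)_{\overline\Q},\Q_p(2))\oplus\Q_p$ \cite[\S9]{Jan90}, so it is potentially semistable \cite{Kis02}. The inertia group of $L_p$ acts on its Weil--Deligne representation unipotently and through a finite quotient, hence trivially. So it is semistable over $L_p$. The extension defined by $\kappa$ is a quotient of $\widetilde\rM\oplus\rT$, which proves (3).
\end{proof}

\subsection{Annihilation of Selmer classes}

The local Weil--Deligne representations of $\rV$ are pure of weight $-1$ in the sense of the monodromy-weight conjecture. Indeed, purity holds for elliptic curves and is preserved by tensor products. Hence $\rH^1(\Q_v,\rV)=0$ for $v\neq p$ (see also \cite[Lemma 4.6]{Liu19}), and $\rH^1_g(\Q_p,\rV)=\rH^1_f(\Q_p,\rV)$. The latter space is isotropic for the local Tate pairing.

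We also need a theorem of T.~Liu \cite{TLiu07}. Let $P$ be a lattice in a $p$-adic representation of $\rG_{L_p}$. Suppose that every $P/p^r$ is a quotient of two lattices in a semistable representation, with Hodge--Tate weights in an interval independent of $r$. Then $P\otimes\Q_p$ is semistable.

\begin{theorem}\label{th:annihilate}
Keep the assumptions made at the beginning of \S\ref{ss:3}, and let $p$ be any prime. Let $U\subset\rV$ be an irreducible subrepresentation. If some admissible $\tau$ has a nonzero fixed vector in $U$, then $\rH^1_f(\Q,U)=0$.
\end{theorem}

\begin{proof}
Suppose that $s\in\rH^1_f(\Q,U)\subset\rH^1_f(\Q,\rV)$ is nonzero. After scaling, we may represent it by a cocycle with values in $\rT\cap U$, whose class in $\rH^1(\Q_v,\rT)$ is zero for $v=\infty$ and for all $v\mid N$ other than $p$. It is unramified at every $v\nmid N$, since $\rT(-1)^{\Frob_v=1}=0$.

\emph{Step 1: choice of primes.} The group $\varrho(\rG_\Q)$ contains a central element that acts on $\rV$ by a scalar different from $1$. So $\rH^1(\varrho(\rG_\Q),\rV)=0$, and $s$ restricts to a nonzero equivariant homomorphism on $\ker\varrho$. Its values span $U$. Since $1$ is a simple eigenvalue of $\tau$, we have $U\not\subset(\tau-1)\rV$. For $h\in\ker\varrho$ we have $s(h\tau)=s(h)+s(\tau)$. Replacing $\tau$ by a suitable $h\tau$, we may therefore assume that
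\begin{equation}\label{eq:stau}
s(\tau)\notin(\tau-1)\rV.
\end{equation}
For each $n>c$, the Chebotarev density theorem gives a prime $\ell_n\nmid Nq_0$ such that $\Frob_{\ell_n}$ and $\tau$ have the same image under $(s,\varrho)$ in $(\rT/p^n)\rtimes\bG(\Z/p^n)$. It is a $(\tau,n)$-prime. Let $\kappa_n$ be the class given by Proposition \ref{pr:classes}. The sum of all local Tate pairings of $s$ and $\kappa_n$ is zero. The terms away from $p$ and $\ell_n$ vanish, so
\begin{equation}\label{eq:sum}
\langle s,\kappa_n\rangle_{\ell_n}+\langle s,\kappa_n\rangle_p=0\qquad\text{in }\Z/p^n.
\end{equation}

\emph{Step 2: the term at $\ell_n$.} Let $y_n\in\rT/p^n$ be the value of $\kappa_n$ on a generator of tame inertia at $\ell_n$. Then $\tau y_n=uy_n$, and $y_n\notin p^c\rT/p^n\rT$. Passing to a subsequence, we may assume that $y_n$ converges to some $y\in\rT$. Then $y\neq0$ and $\tau y=uy$. The orthogonal complement of $y$ contains the hyperplane $(\tau-1)\rV$, so it equals this hyperplane. By \eqref{eq:stau}, $\langle s(\tau),y\rangle\neq0$. Up to a unit, $\langle s,\kappa_n\rangle_{\ell_n}$ equals $\langle s(\tau),y_n\rangle$. So the first term of \eqref{eq:sum} has bounded valuation as $n\to\infty$.

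\emph{Step 3: the term at $p$.} The groups $\rH^1(\Q_p,\rT/p^r)$ are finite. Passing to a further subsequence, we may assume that the localizations of the $\kappa_n$ at $p$ converge to a class $\kappa_\infty\in\rH^1(\Q_p,\rT)$. By Proposition \ref{pr:classes} (3) and the theorem of T.~Liu, the extension defined by $\kappa_\infty$ is semistable over $L_p$. So $\kappa_\infty$ maps into $\rH^1_f(\Q_p,\rV)$, and $\langle s,\kappa_\infty\rangle_p=0$. Hence the valuation of the second term of \eqref{eq:sum} tends to infinity. This contradicts Step 2.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}\label{ss:proof}

We use two known results, both valid for every $p$ and for forms with or without CM.
\begin{itemize}
\item[(K)] Let $f$ be a newform over $\Q$ of weight $2r$, and $\chi$ a Dirichlet character. If $L(f,\chi,r)\neq0$, then the corresponding Bloch--Kato Selmer group vanishes \cite[Theorem 14.2]{Kat04}.
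\item[(GZK)] Let $g$ be a Hilbert newform of parallel weight $2$ and trivial central character over a totally real field of odd degree. If $L(g,1)\neq0$, then the abelian variety attached to $g$ has finite Mordell--Weil and Shafarevich--Tate groups. This follows from the Gross--Zagier formula \cite{YZZ13} and the Euler system of CM points \cite{Nek07}. One chooses the auxiliary CM extension by \cite{FH95}, different from the field by which $g$ may have CM.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{th:main}]
\emph{$E$ is not a $\Q$-curve.} We are in case (1), (3) or (4). Proposition \ref{pr:generic} provides an admissible element, and Theorem \ref{th:annihilate} applies to $U=\rV$.

\emph{$E$ is a $\Q$-curve without CM.} We are in case (1) or (5). By \eqref{eq:E0} we may replace $E$ by $E_0\otimes F$. This preserves the hypothesis of (1), since $\SL_2(\FF_p)$ is perfect and acts irreducibly. By Proposition \ref{pr:basechange} and Theorem \ref{th:annihilate}, $\rH^1_f(\Q,\rV')=0$. If $F$ is not Galois, then $\rV''$ is irreducible, and $\rH^1_f(\Q,\rV'')=0$ for the same reason. If $F$ is Galois, then $\varsigma=\chi\oplus\chi^{-1}$ for a cubic Dirichlet character $\chi$. The symmetric cube $L$-function is entire \cite{KS99}, so \eqref{eq:split} gives $L(E_0,\chi^{\pm1},1)\neq0$. Then $\rH^1_f(\Q,\rV'')=0$ by (K).

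\emph{$E$ has CM by an imaginary quadratic field $\mathcal K$.} Over $\overline\Q_p$, each $V_p(E^{\sigma_j})$ is the sum of two eigenlines for $\mathcal K$. So $\rV$ is the sum of eight lines indexed by $\{\pm\}^3$. The group $\rG_\Q$ permutes the three signs through $S_3$, and the elements outside $\rG_{\mathcal K}$ also reverse all of them. There are two orbits, of sizes $2$ and $6$, so
\[\rV\otimes\overline\Q_p\simeq\Ind_{\mathcal K}^\Q\xi\ \oplus\ \Ind_F^\Q\bigl(\Ind_{F\mathcal K}^F\xi'\bigr)\]
for algebraic Hecke characters $\xi$ and $\xi'$. Before the Tate twist, $\Ind_{\mathcal K}^\Q\xi$ has Hodge types $(3,0),(0,3)$, and $\Ind_{F\mathcal K}^F\xi'$ has Hodge types $(2,1),(1,2)$ at every real place.

Each of these two planes is spanned by two opposite lines. The alternating pairing on $\rV$ is thus nondegenerate on it, and its determinant is $\varepsilon$. By automorphic induction, the planes correspond to a newform $f$ of weight $4$ over $\Q$ and a Hilbert newform $g$ of parallel weight $2$ over $F$, both with trivial central character. We have $L(0,\sM(E))=L(f,2)L(g,1)$, so both factors are nonzero. The theorem follows from (K), (GZK) and Shapiro's lemma.
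\end{proof}

\appendix

\section{Existence of admissible elements}\label{ss:a}

We write $\bar\rho$ and $\bar\varrho$ for the reductions modulo $p$. Recall that for $p\geq5$, a closed subgroup of $\GL_2(\Z_p)$ whose reduction contains $\SL_2(\FF_p)$ contains $\SL_2(\Z_p)$, and that the latter group is topologically perfect.

\subsection{The generic case}

\begin{proposition}\label{pr:generic}
Suppose that $E$ is not a $\Q$-curve. In cases (1), (3) and (4) of Theorem \ref{th:main}, there is an admissible element.
\end{proposition}

\begin{proof}
\emph{Step 1: it suffices to find an element of type I or II.} As $\varrho$ has open image, we may multiply $\varrho(\tau)$ on the right by any $(h_1,h_2,h_3)\in\bG^\circ(\Z_p)$ close to $1$. In type I, let $v\neq0$ be fixed by $\rho(\tau^3)$, and let the $h_j$ fix $v$, $\tau v$ and $\tau^2v$. In type II, let $h_1$ fix an $\epsilon$-eigenvector of $\rho(\tau)$. This preserves the type, and we can choose the common determinant so that $u$ is not a root of unity. In type II we then vary $h_2$ in $\SL_2(\Z_p)$, so that $\epsilon b$ avoids $2u$ and $1+u^2$. The new element is admissible by \eqref{eq:eigenvalues}.

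If $p\neq3$, it even suffices to find a $3$-cycle $\tau$ such that $\bar\rho(\tau^3)$ has an eigenvalue of order prime to $3$. Indeed, the pro-$3$ part $\tau'$ of $\tau$ is then a $3$-cycle. The matrix $\rho(\tau'^3)$ has finite $3$-power order, and it has an eigenvalue that is congruent to $1$, hence equal to $1$.

\emph{Step 2: case (3).} Let $F_0$ be the quadratic subfield of $\TF$, and let $M$ be the maximal pro-$2$ extension of $\Q$ in $\Q(\mu_{p^\infty})$. By hypothesis $F_0\not\subset M$. Let $P$ be a Sylow pro-$3$ subgroup of $\rG_\Q$. It lies in the normal subgroup $\rG_{F_0M}$. By the Frattini argument, the normalizer of $P$ surjects onto $\Gal(F_0M/\Q)$. So it contains an element $\iota$, generating a pro-$2$ group, that is nontrivial on $F_0$ and is complex conjugation on $M$. Then $\iota$ is a transposition and $\varepsilon(\iota)=-1$. After conjugating $P$ and $\iota$, we may assume that $\iota\in\rG_F$.

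The element $\iota^2$ acts trivially on the quotient $A_3$ of $P$. Fixed points lift under coprime actions, so there is a $3$-cycle $g\in P$ that commutes with $\iota^2$. Put $\tau=g^{-1}\iota g\iota^{-1}\in P$. It is a $3$-cycle with $\varepsilon(\tau)=1$ and $\iota\tau\iota^{-1}=\tau^{-1}$.

Let $\alpha^{\pm1}$ be the eigenvalues of $\rho(\tau^3)$. We have $\alpha\neq-1$, since $\tau$ generates a pro-$3$ group. If $\alpha=1$, then $\tau$ is of type I. Otherwise $\rho(\iota)$ exchanges the two eigenlines of $\rho(\tau^3)$, so it has trace $0$. Its determinant is $-1$, so its eigenvalues are $\pm1$, and $\iota$ is of type II.

\emph{Step 3: case (4).} Let $G\subset\bar\varrho(\rG_\Q)$ be the subgroup on which $\varepsilon\bmod p$ takes values of order prime to $3$. As $F\not\subset\Q(\mu_p)$, the map $G\to A_3$ is onto. Let $G_0$ be its kernel, and let $P$ be a Sylow $3$-subgroup of $G_0$. The three projections $P_j$ of $P$ lie in $\SL_2(\FF_p)$, so they are cyclic and $P$ is abelian.

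We claim that $P_j$ is inverted by an element of the $j$-th projection of $G_0$. By symmetry we may take $j=1$. That projection contains all $2$-elements of $\bar\rho(\rG_F)$, so it suffices to invert $P_1$ inside $\bar\rho(\rG_F)$. If $\bar\rho$ is reducible, then $p\equiv2\bmod3$ and $P_1=1$. Otherwise $\bar\rho$ is absolutely irreducible, since it is odd. Its determinant takes a nonsquare value, since $F$ has odd degree. By Dickson's classification, the image contains $\SL_2(\FF_p)$, or normalizes a Cartan subgroup without being contained in it, or has projective image $S_4$. The claim holds in each of these cases.

Let $H$ be the normalizer of $P$ in $G$. It surjects onto $A_3$ by the Frattini argument. By the Schur--Zassenhaus theorem, $H\cap G_0=P\rtimes C$ for a subgroup $C$ of order prime to $3$, unique up to conjugacy. The $j$-th projection of $H\cap G_0$ is the normalizer of $P_j$ in the $j$-th projection of $G_0$. So the claim gives $P^C=1$. By the Frattini argument again, the normalizer of $C$ in $H$ contains a $3$-cycle $\bar\tau$ of $3$-power order. Then $\bar\tau^3$ lies in $P$ and normalizes $C$, so $\bar\tau^3\in P^C=1$. We conclude by Step 1.

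\emph{Step 4: case (1).} Here $\rho(\rG_{\TF})\supset\SL_2(\Z_p)$. If $F$ is not Galois, we can multiply any transposition in $\rG_F$ by an element of $\rG_{\TF}$ so that $\rho(\tau)=\mathrm{diag}(1,u)$. This element is of type II.

Suppose that $F$ is Galois. Let $S\subset\SL_2(\FF_p)^3$ be the last term of the derived series of $\bar\varrho(\rG_F)$. It surjects onto each factor and is normalized by a $3$-cycle. By Goursat's lemma, either $S=\SL_2(\FF_p)^3$, or the image of $S$ in $\mathrm{PSL}_2(\FF_p)^3$ maps isomorphically to each factor. In the first case, we can multiply any $3$-cycle by an element of $S$ so that $\bar\rho(\tau^3)$ has the eigenvalue $1$.

In the second case, a Sylow $p$-subgroup $S_p$ of $S$ has order $p$. By the Frattini argument some $3$-cycle $\tau$ normalizes $S_p$. It acts on $S_p$ by some $w\in\FF_p^\times$. Multiplying $\tau$ by an element of the normalizer of $S_p$ in $S$, we can change $w$ by any square without changing $u\bmod p$. So we may assume that $wu$ has order prime to $3$. The eigenvalues $\alpha,\beta$ of $\bar\rho(\tau^3)$, suitably ordered, satisfy $\alpha/\beta=w^3$ and $\alpha\beta=u^3$. So $\alpha^2=(wu)^3$, and $\alpha$ has order prime to $3$. In both cases we conclude by Step 1.
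\end{proof}

\subsection{The base change case}

\begin{proposition}\label{pr:basechange}
Let $E=E_0\otimes F$, where $E_0$ has no CM, and suppose that we are in case (1) or (5) of Theorem \ref{th:main}. Then some admissible element has a nonzero fixed vector in $\rV'$. If $F$ is not Galois, the same holds for $\rV''$.
\end{proposition}

\begin{proof}
Let $\rho_0$ be the representation of $\rG_\Q$ on $T_pE_0$. A $3$-cycle $\tau$ for which $\rho_0(\tau)$ has eigenvalues $1$ and $u$, with $u$ not a root of unity, is admissible and fixes a vector in $\rV'$. Consider next a transposition $\tau\in\rG_F$ for which $\rho_0(\tau)$ has eigenvalues $-1$ and $-u$, again with $u$ not a root of unity. Its eigenvalues are $-u^2,-u,-1,-u^{-1}$ on $\rV'$, and $\pm1,\pm u$ on $\rV''$. So it is admissible and fixes a vector in $\rV''$.

In case (1), such elements exist because $\rho_0(\rG_{\TF})\supset\SL_2(\Z_p)$. In case (5), we can prescribe $\rho_0(\tau)\in\rho_0(\rG_\Q)$ and $\tau|_{\TF}$ independently. The group $\rho_0(\rG_\Q)$ is open, so it contains matrices of the first kind near the identity, and matrices of the second kind near a complex conjugation.
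\end{proof}

\end{document}
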